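# The Boltzmann equation for hard spheres and their mixtures holds for $c|\log\varepsilon|$ mean free times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Boltzmann equation from a gas of hard spheres of diameter of order $\varepsilon$ on $\mathbb T^3$, over $c|\log\varepsilon|$ mean free times and with a polynomial rate. The gas may contain finitely many species with different masses and diameters. The Boltzmann solution may be far from equilibrium, provided that it has a Gaussian upper bound and no vacuum. The longest times previously reached on the torus, by Deng, Hani and Ma, were $(\log|\log\varepsilon|)^{1/2}$. As a consequence, the Navier–Stokes–Fourier equations follow from Newton's laws for Knudsen numbers down to order $|\log\varepsilon|^{-1/2}$.

## 1. Introduction

### The model and the theorem

Fix finitely many species $a$, with masses $m_a>0$ and diameters $\varepsilon\sigma_a$, where $0<\sigma_a\le1$. Put $\sigma_{ab}=(\sigma_a+\sigma_b)/2$. A particle is a triple $z=(a,x,v)$ with $x\in\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and $v\in\mathbb R^3$. Integration in $z$ includes the sum over $a$. Particles move freely and collide elastically.

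Let $\alpha\ge1$ be the inverse Knudsen number and let $\mu=\alpha\varepsilon^{-2}$. The initial configuration has the grand-canonical law
$$\frac1{\mathcal Z}\frac{\mu^N}{N!}\prod_{i=1}^Nf_0(z_i)\,\mathbf 1_{\text{no overlap}}\,dz_1\cdots dz_N,\qquad N\ge0 .$$
The correlation functions $\rho_k$ are defined by
$$\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}\varphi\big(z_{i_1}(t),\dots,z_{i_k}(t)\big)=\mu^k\int\varphi\,\rho_k(t).$$

For a given $z=(a,x,v)$, write
$$\int\cdots\,dB=\sum_b\sigma_{ab}^2\int_{\mathbb R^3}\int_{\mathbb S^2}\cdots\,\big((v-v_*)\cdot\omega\big)_+\,d\omega\,dv_*,$$
$$v'=v-\tfrac{2m_b}{m_a+m_b}\big((v-v_*)\cdot\omega\big)\omega,\qquad v_*'=v_*+\tfrac{2m_a}{m_a+m_b}\big((v-v_*)\cdot\omega\big)\omega .$$
The Boltzmann system is $(\partial_t+v\cdot\nabla_x)f=\alpha Q(f,f)$ with $f(0)=f_0$, where
$$Q(f,f)(z)=\int\big[f(a,x,v')f(b,x,v_*')-f(a,x,v)f(b,x,v_*)\big]\,dB .$$

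Fix $A,\beta>0$, and put $e(z)=m_a|v|^2$ and $M=e^{-\beta e}$. We assume that $f$ is a continuous mild solution on $[0,T]$, of total mass $1$, such that
$$0\le f\le AM,\qquad \sum_a\int f(t,a,x,v)\,dv\ge\frac1A,\qquad |f_0(a,x+y,v)-f_0(a,x,v)|\le A|y|M. \tag{H}$$

**Theorem 1.** There are $c,\gamma,\varepsilon_0>0$, depending only on $A$, $\beta$ and the $m_a,\sigma_a$, with the following property. Suppose that $\varepsilon\le\varepsilon_0$, that $\alpha,T\ge1$, that (H) holds, and that
$$\alpha T\le c\,|\log\varepsilon| .$$
Then
$$\sup_{0\le t\le T}\big\|\rho_k(t)-f(t)^{\otimes k}\big\|_{L^1}\le\varepsilon^{1/200}\qquad\text{for }1\le k\le\varepsilon^{-\gamma}.$$

### Previous results and what is new

Lanford [14] proved convergence for a fraction of one mean free time; see also [4, 10]. Ampatzoglou, Miller and Pavlović [2] extended this short-time theorem to mixtures.

Deng, Hani and Ma [6] treated one species in $\mathbb R^d$ on every fixed interval of regularity. Their proof reaches times of order a power of $\log|\log\varepsilon|$. In the remark after their main theorem they ask whether this can be improved, "say to $t_{\rm fin}\sim|\log\varepsilon|$". On $\mathbb T^2$ and $\mathbb T^3$ they obtain the range $\alpha T\ll(\log|\log\varepsilon|)^{1/2}$, and they note that an improvement seems hard with their methods [7].

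Later work treats periodic boxes in higher dimensions [12], short-range potentials on fixed intervals [15], and short-range potentials on the same doubly logarithmic scale [8].

Theorem 1 reaches the scale $|\log\varepsilon|$ on $\mathbb T^3$, an exponential improvement that is new already for one species. To my knowledge it is also the first long-time derivation for spheres of unequal masses. Its limitations compared with [7] are that it uses dimension three, a fixed $A$, and the lower bound on the density in (H).

Heuristically, the collision history of one particle grows exponentially in $\alpha T$, and it contains the whole gas once $\alpha T\sim|\log\varepsilon|$. This is therefore the natural limit for arguments that follow a small fraction of the particles. I do not claim that the Boltzmann equation fails at later times.

Here is the consequence for Hilbert's sixth problem. Take one species with $m=\sigma=1$, and a smooth mean-zero solution $(u,\varrho)$ of the incompressible Navier–Stokes–Fourier system on $[0,T_*]\times\mathbb T^3$. For small $\eta>0$ put
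$$f_\eta=(2\pi)^{-3/2}e^{-|v|^2/2}\Big[1+\eta\Big(\tfrac{5-|v|^2}2\,\varrho(\eta t,x)+v\cdot u(\eta t,x)\Big)\Big].$$
By [11], in the form stated in [7, §1.3.1], the Boltzmann equation with $\alpha=1/\eta$ has a solution $f$ on $[0,T_*/\eta]$ with
$$|f-f_\eta|+|\nabla_x(f-f_\eta)|\le C\eta^{3/2}e^{-|v|^2/4}.$$
This solution satisfies (H) uniformly in $\eta$, so Theorem 1 gives the following.

**Corollary 2.** For the gas started from $f(0)$, one has $\sup_{t\le T_*/\eta}\|\rho_1(t)-f_\eta(t)\|_{L^1}\le C\eta^{3/2}$ for all small $\eta\ge C|\log\varepsilon|^{-1/2}$.

The range in [7] is $\eta\gg(\log|\log\varepsilon|)^{-1/4}$.

### Method

The proof of Theorem 1 does not use the results of [6, 7]. It has three ingredients.

1. We erase particles that travel very close together with nearly equal velocities. With high probability nothing is erased. Together with a virial estimate, erasure makes the time spent in crowded configurations uniformly small.
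2. We expand correlation functions that are centered in only some variables. A centered variable stops being centered at its first event. Its velocity is then still free when it approaches another particle, and this gains a power of $\varepsilon$. Recollisions among the other particles have weight one and are never counted.
3. We justify the truncation of the hierarchy pathwise, by a second-moment argument. The truncation order loses only a constant factor per mean free time, which gives the logarithmic range.

Centered correlations and time layers come from [16] and [6], and geometrically growing cutoffs come from [3]. The dual evolution of observables is used in [9]. A related delayed integration of collision parameters appears in [15]. Lemma 3 is of Povzner type. Lemma 5 is a localized form of the virial argument of [13], modelled on the interaction Morawetz estimate [5].

## 2. Preliminaries

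Write $\langle v\rangle=1+|v|$ and $\ell=|\log\varepsilon|$. Inside $\int dB$ we use
$$z_*=(b,x+\varepsilon\sigma_{ab}\omega,v_*),\qquad z'=(a,x,v'),\qquad z_*'=(b,x-\varepsilon\sigma_{ab}\omega,v_*').$$
Both $(z,z_*)$ and $(z',z_*')$ are pairs of touching spheres that separate in backward time. Energy conservation gives $M(z')M(z_*')=M(z)M(z_*)$.

The bound $f\le AM$ prevents the local mass from concentrating near one velocity or escaping to infinity. Hence (H) gives constants $c_0,C_0>0$ with
$$\int f(t,b,x,v_*)\,dB\ge2c_0\langle v\rangle,\qquad \int M(z_*)\,dB\le C_0\langle v\rangle .$$
Set $D=\max(1,A,4A^2C_0/c_0)$.

**Lemma 3.** There are $q,\lambda\ge1$ such that $p=(1+e)^q$ satisfies
$$8D\int\big[p(z')+p(z_*')+p(z_*)\big]M(z_*)\,dB\le(\lambda+c_0\langle v\rangle)\,p(z).$$

*Proof.* Put $\hat v=v/|v|$ and $k_{ab}=4m_am_b/(m_a+m_b)^2\in(0,1]$. As $|v|\to\infty$ with $\hat v,\omega,v_*$ fixed,
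$$e(z_*')/e(z)\to k_{ab}(\hat v\cdot\omega)^2,\qquad e(z')/e(z)\to1-k_{ab}(\hat v\cdot\omega)^2 .$$
Both limits are less than $1$ for almost every $\omega$. Also $p(z'),p(z'_*)\le p(z)p(z_*)$. By dominated convergence, the integral divided by $\langle v\rangle p(z)$ has a limit, which is independent of $\hat v$ and tends to $0$ as $q\to\infty$. Choose $q$ to handle large $|v|$, and then $\lambda$ to handle bounded $|v|$. ∎

**Lemma 4.** $|f(t,a,x+y,v)-f(t,a,x,v)|\le2A|y|\,e^{\lambda\alpha t}p(z)M(z)$.

*Proof.* Let $d$ be this difference, and let $\Delta=\sup e^{-\lambda\alpha t}|d|/(pM)$, which is finite. Subtract the two Boltzmann equations. Then $d$ is transported with damping at least $\alpha c_0\langle v\rangle$. By Lemma 3, its source is at most
$$\tfrac18\alpha\Delta e^{\lambda\alpha t}(\lambda+c_0\langle v\rangle)pM .$$
Integration along characteristics gives $\Delta\le A|y|+\Delta/8$. ∎

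**Parameters.** Put $\gamma=1/(4000q)$ and
$$K=\varepsilon^{-4\gamma},\quad r=\varepsilon^{15/16},\quad r'=\varepsilon^{7/16},\quad \kappa=\varepsilon^{-1/16},\quad\zeta=\varepsilon^{1/32},$$
$$h=2\varepsilon/\zeta,\qquad h'=r/\zeta,\qquad\delta_0=\varepsilon^{1/100},\qquad\delta(s)=\delta_0e^{\lambda\alpha s}.$$
Below we fix a small constant $\tau$ and a large constant $\Lambda\ge2$. Set
$$t_j=\min(j\tau/\alpha,T),\qquad K_j=\Lambda^{-j}K ,$$
and call $[t_j,t_{j+1}]$ *layer $j$*. Finally choose $c\le1$ so small that $\alpha T\le c\ell$ implies
$$\delta(T)\le\varepsilon^{1/150},\qquad K_j\ge\varepsilon^{-2\gamma}\quad\text{for }j\le\alpha T/\tau+2 .$$

Constants $C$ depend only on $A,\beta,m_a,\sigma_a$, and not on $\tau,\Lambda,c$. We always take $\varepsilon$ small. Note that $\alpha,T\le\ell$ and $K\le K^q=\varepsilon^{-1/1000}$.

Lemmas 3 and 4 give
$$\nu(t,z):=\int f(t,z_*)\,dB\ge c_0\langle v\rangle, \tag{1}$$
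$$\Big|\int\big[f(z')f(z'_*)-f(z)f(z_*)\big]dB-Q(f,f)(z)\Big|\le\varepsilon^{1/2}(\lambda+c_0\langle v\rangle)p(z)M(z). \tag{2}$$

For a finite configuration $Z$, let $|Z|$ be its number of particles and let $M(Z)=\prod_iM(z_i)$. Its *size* is
$$\|Z\|=\sum_i(1+e(z_i)).$$
The flow conserves size. If $\|Z\|\le K$, all speeds are at most $V:=C\sqrt K$.

**Lemma 5.** Along any hard-sphere trajectory of size at most $K$ and duration at most $T$,
$$\int\sum_{i\ne l}\mathbf 1_{|x_i-x_l|\le r}\,|v_i-v_l|^2\,ds\le CrK^4T.$$

*Proof.* Cut time into at most $CKVT$ intervals of length at most $(100KV)^{-1}$. At the start of an interval, join particles at distance at most $(10K)^{-1}$. Different connected components stay more than $r$ apart during the interval. Each component lifts isometrically to $\mathbb R^3$.

For one component put
$$\phi(x)=(r^2+|x|^2)^{1/2},\qquad I(s)=\sum_{i,l}m_im_l\,\phi(x_i-x_l).$$
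Then $I'=2\sum_im_iv_i\cdot\nabla\Phi(x_i)$, where $\Phi=\sum_lm_l\phi(\cdot-x_l)$ is convex. In particular $|I'|\le CK^2V$.

At a collision of $i$ and $l$, the jump of $I'$ is a nonnegative multiple of
$$(x_i-x_l)\cdot\big(\nabla\Phi(x_i)-\nabla\Phi(x_l)\big)\ge0 .$$
Between collisions,
$$I''\ge(Cr)^{-1}\sum_{i\ne l}\mathbf 1_{|x_i-x_l|\le r}|v_i-v_l|^2 .$$
Integrate, and sum over components and intervals. ∎

## 3. Erasure and the truncated hierarchy

Let
$$U(z_i,z_l)=\kappa\,\mathbf 1_{|x_i-x_l|\le r,\ |v_i-v_l|\le r'},\qquad U(Z)=\sum_{i\ne l}U(z_i,z_l).$$
Give each ordered pair of labels an independent Poisson clock of rate $\kappa$. A ring of the clock $(i,l)$ is *effective* if both particles are present and $U(z_i,z_l)\neq0$. The *erasing dynamics* is the hard-sphere dynamics in which $i$ is erased at each effective ring of $(i,l)$. Let $\bar\rho_k$ be its correlation functions.

For a configuration $Z$ at time $t$, let $Z(s)$, $s\le t$, be its backward hard-sphere trajectory, with incoming velocities at collision times. The trajectory *dies* at once if $Z$ has an overlap. Otherwise it dies if it meets a grazing collision, simultaneous collisions or an accumulation of collisions. Spheres that touch at time $t$ and separate backward do not count as colliding. All functions are zero on a dead trajectory.

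The BBGKY hierarchy of the erasing dynamics on layer $j$ is
$$F(t,Z)=e^{-\int_{t_j}^tU}F(t_j,Z(t_j))+\int_{t_j}^te^{-\int_s^tU}(\mathcal CF)(s,Z(s))\,ds. \tag{3}$$
Here $U$ is integrated along the trajectory, and
$$\mathcal CF(Z)=\sum_i\Big\{\alpha\int\big[F(Z\setminus z_i,z_i',z_*')-F(Z,z_*)\big]dB-\mu\int U(z_i,y)F(Z,y)\,dy\Big\}.$$
We solve (3) by iteration, so that it holds for every $Z$. Let $|\mathcal C|$ be the operator with all signs positive. For $0\le\theta\le3/4$ define
$$W_\theta(Z)=(8D)^{|Z|}M(Z)\,e^{\theta\beta\|Z\|}.$$
Since $\mu\int U(z,y)\,dy\le C\alpha\varepsilon^2$, we have
$$|\mathcal C|W_\theta\le C\alpha\|Z\|\,W_\theta . \tag{4}$$

On layer $j$ put $\theta(s)=\alpha(s-t_j)/(4\tau)\in[0,1/4]$. For $\theta_0\in\{0,1/2\}$,
$$\partial_sW_{\theta_0+\theta(s)}=\frac{\alpha\beta}{4\tau}\|Z\|\,W_{\theta_0+\theta(s)} . \tag{5}$$
For small $\tau$, (4) and (5) show that $W_{\theta_0+\theta(s)}$ is a supersolution of (3). This is Lanford's estimate:

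**Lemma 6.** Let $\theta_0\in\{0,1/2\}$. If $|F(t_j)|\le W_{\theta_0}$, then $|F(t)|\le W_{\theta_0+1/4}$ on layer $j$. The same holds with $|\mathcal C|$ in place of $\mathcal C$.

Let $F^j$ solve (3) on layer $j$ with the data
$$F^0(0)=\rho(0)\,\mathbf 1_{\|Z\|\le K_0},\qquad F^j(t_j)=F^{j-1}(t_j)\,\mathbf 1_{\|Z\|\le K_j}.$$
Then $F^j(t)$ vanishes for $\|Z\|>K_j$, so the iteration is finite. Also $F^j(t,\emptyset)=1$. We write $F^j_k$ for the $k$-particle component.

**Proposition A.** For every $j$,
$$|F^j(t_j,Z)|\le5D^{|Z|}M(Z),\qquad\text{and hence}\qquad|F^j(t)|\le5W_{1/4}\ \text{ on layer }j. \tag{6}$$
Moreover, $\|F_k^j(t)-f(t)^{\otimes k}\|_1\le Ck\varepsilon^{1/150}$ on layer $j$ for $k\le\varepsilon^{-\gamma}$.

**Proposition B.** On layer $j$, $\|\bar\rho_k(t)-F^j_k(t)\|_1\le\exp(-\varepsilon^{-\gamma})$ for $k\le\varepsilon^{-\gamma}$.

*Proof of Theorem 1.* By Proposition B and (6), the expected number of erasures is
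$$\mu^2\int_0^T\!\!\int U(z_1,z_2)\,\bar\rho_2\le T\mu^2\kappa\big(Cr^3r'^3+e^{-\varepsilon^{-\gamma}}\big)\le C\ell^3\varepsilon^{1/16}.$$
Since $\rho_k(0)\le f_0^{\otimes k}$, the factorial moments of $N$ are at most those of a Poisson variable of mean $\mu$. Thus
$$\mathbb EN^{2k}\le(\mu+2k)^{2k}\le C\mu^{2k}\qquad(k\le\varepsilon^{-\gamma}). \tag{7}$$
The two dynamics agree unless an erasure occurs. By Cauchy–Schwarz,
$$\|\rho_k(t)-\bar\rho_k(t)\|_1\le C\ell^{3/2}\varepsilon^{1/32}.$$
Add the errors in Propositions A and B, and use $\gamma\le1/4000$. ∎

## 4. A partially centered expansion

We prove Proposition A by induction on $j$. The bound (6) holds for $j=0$. In Sections 4 and 5 we assume it on layers $0,\dots,j$, and we fix $t$ in layer $j$.

### States

A *state* $\xi$ at time $s$ is a finite configuration whose particles, called *lines*, are marked *hot* or *cold*. Each cold line has a birth time $s_0\ge s$, and its *age* is $s_0-s$. If $H$ is the set of cold lines, define
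$$G(\xi)=\sum_{S\subset H}(-1)^{|H\setminus S|}\,F(s,Z_{\rm hot}\cup Z_S)\prod_{i\in H\setminus S}f(s,z_i),$$
where $F=F^n$ on layer $n$. Thus $G$ is centered exactly in the cold variables.

Write $G_i[\cdots]$ for the value of $G$ when line $i$ is replaced by the listed lines. Superscripts h and c give their marks. For all positions, overlapping or not,
$$G_i[z^{\rm c}]=G_i[z^{\rm h}]-f(z)\,G_i[\emptyset]. \tag{8}$$
To *convert* a cold line means to apply (8) to it.

We start at time $t$ from a state of size at most $K_{j+1}$. Either all its lines are hot, or all are cold with birth time $t+1$. States move backward in time. The hot lines follow their own hard-sphere trajectory, and the cold lines move freely. We use three terms.

- An ordered pair of distinct lines $(i,l)$ is *engaged* if $i$ is cold, has age at least $h$, and $|x_i-x_l|\le\zeta\cdot\mathrm{age}(i)$.
- A cold line is *young* if its age is less than $h'$.
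- A time is *regular* if no line is young and all hot lines are more than $r$ apart.

Suppose that no pair is engaged. Then a cold line of age at least $h$ is more than $2\varepsilon$ from every other line. A cold line that is not young is more than $r$ from every other line.

### One step

Move the state backward until a pair is engaged, the bottom of the layer is reached, or the hot trajectory dies. We check below that at most one line is young and that no cold line collides during this motion. Hence each $Z_{\rm hot}\cup Z_S$ follows its own backward trajectory. Equation (3) and the Boltzmann equation give
$$\begin{aligned}\frac{dG}{ds}={}&-U(Z_{\rm hot})G+\alpha\sum_i\Gamma_i-\mu\sum_i\int U(z_i,y)\,G_i[z_i^{\rm h},y^{\rm h}]\,dy\\&-2\sum_{i\text{ young}}\ \sum_{l\text{ hot}}U(z_i,z_l)\,G_i[z_i^{\rm h}],\end{aligned} \tag{9}$$
where
$$\Gamma_i=\int\big(G_i[z_i'^{\rm h},z_*'^{\rm h}]-G_i[z_i^{\rm h},z_*^{\rm h}]\big)dB-\mathbf 1_{i\text{ cold}}\,Q(f,f)(z_i)\,G_i[\emptyset].$$
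Here we used that the terms of $G$ with $i\in S$ add up to $G_i[z_i^{\rm h}]$.

At regular times, and only then, we use (8) to rewrite $\Gamma_i$ as
$$\Gamma_i=-\nu(z_i)G+\int\Big(G_i[z_i'^{\rm h},z_*'^{\rm c}]+f(z_*')\,G_i[z_i'^{\rm c}]-G_i[z_i^{\rm h},z_*^{\rm c}]\Big)dB+g_i\,G_i[\emptyset]. \tag{10}$$
The new cold line is born at the current time. If $i$ is hot, then $g_i=\int f(z_i')f(z_*')\,dB$. If $i$ is cold, then $g_i$ is the difference estimated in (2).

Now apply Duhamel's formula with the damping
$$U(Z_{\rm hot})+\mathbf 1_{\rm regular}\,\alpha\sum_i\nu(z_i).$$
The resulting terms are of four kinds.

- **Regular events.** These are the terms of (10) other than the damping.
- **Exceptional events.** These are all other source terms in (9). After such an event, convert the young line if there still is one.
- **Engagements.** If the motion ends with an engaged pair, choose one such pair $(i,l)$ by a fixed rule. Convert $i$, and convert $l$ too if it is cold.
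- **Arrival.** The bottom of the layer is reached with no engaged pair.

We repeat the step on each new state. If an event in layer $n$ produces a state of size greater than $K_n$, we stop and call this an *overflow*. On arrival at $t_n>0$ the size is at most $K_n$. Therefore $F^n$ and $F^{n-1}$ give the same $G$, and we continue in layer $n-1$.

It remains to check the claim made before (9). Cold lines are born one at a time, and only when no line is young. So at most one line is young. Only a cold line of age less than $h$ could collide. Just before its birth, all lines were more than $r$ apart. Since its birth only engagements have occurred, and these create no lines. As $Vh=o(r)$, the new line and its hot companion, if it has one, remain more than $2\varepsilon$ from all other lines up to age $h$. They therefore move freely, and they separate from each other.

### Convergence and overflows

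On a layer, put $\widehat W(\xi)=8^{|H|}W_{1/2+\theta(s)}(\xi)$. Consider one step, with absolute values on all coefficients and with $\widehat W$ in place of $G$.

- A conversion multiplies $\widehat W$ by at most $1/4$, summed over its two outcomes.
- The last term of (9) contributes at most $2\kappa Kh'\,\widehat W=o(\widehat W)$.
- As in (4), all other source terms have total rate at most $C\alpha\|\xi\|\widehat W$. By (5), for small $\tau$ they contribute at most $\widehat W/4$.

Thus the events of one step contribute at most $\frac34\widehat W(\xi)$. By (6),
$$|G(\xi)|\le5\cdot2^{|H|}W_{1/4}(\xi)\le5e^{-\beta\|\xi\|/4}\,\widehat W(\xi). \tag{11}$$
Hence the iteration converges absolutely in each layer. Arrivals and overflows, weighted by $\widehat W$, have total weight at most $4\widehat W(\xi)$.

Passing from layer $n$ to layer $n-1$ multiplies $\widehat W$ by at most $e^{\beta K_n/4}$. The starting state has $\widehat W(\xi)\le C^{K_{j+1}}M(\xi)$. By (11), all overflows together contribute at most
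$$\sum_{n\le j}\exp\big(-\beta K_n/4+CK_{n+1}\big)M(\xi)\le e^{-K_{j+1}}M(\xi), \tag{12}$$
provided that $\Lambda$ is large.

## 5. Proof of Proposition A

It remains to bound the *diagrams*, that is, the sequences of events that reach time $0$ without overflow. All their states have size at most $K$. From now on we ignore the layers, so a step runs from one event to the next.

Divide each $G(\xi)$ by $M(\xi)$ and take absolute values. Then $dB$ becomes $M(z_*)\,dB$, and each factor $f$ becomes $f/M$, which we bound by $A$.

### The value at time zero

Let $\chi_i$ indicate that some particle of the random initial configuration overlaps $z_i$. The definition of the ensemble gives
$$\rho(0,Z)=\mathbf 1_{\text{no overlap}}\prod_if_0(z_i)\ \mathbb E\prod_i(1-\chi_i).$$
In the final state of a diagram, the cold lines overlap no line. Hence
$$|G(\xi)|\le\prod_if_0(z_i)\ \mathbb E\prod_{i\text{ hot}}(1-\chi_i)\prod_{i\text{ cold}}\chi_i .$$
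The cold lines are more than $r$ apart, so the particles overlapping them are distinct. Since $\rho_k(0)\le f_0^{\otimes k}$, the expectation is at most $(C\mu\varepsilon^3)^{|H|}$. Therefore
$$|G(\xi)|/M(\xi)\le D^{\#\text{hot}}\,\delta_0^{\#\text{cold}}. \tag{13}$$

### Hidden lines

Every cold line ends at the first event in which it takes part. Call it *hidden* if it ends as the first member of the chosen engaged pair. All other lines are *visible*. In particular, the partner of a hidden line in its engagement is visible.

This classification depends only on the discrete data of the diagram, namely the types and labels of its events. For each hidden line we set aside some integration variables, according to how it was born.

1. Born as $z_*'$ in (10): set aside the component of $v_*$ orthogonal to $\omega$. Neither $z_i'$ nor $(v_i-v_*)\cdot\omega$ depends on it.
2. Born as $z_i'$ in (10): set aside $(b,\omega,v_*)$.
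3. Born as $z_*$ in (10): set aside $(b,\omega,v_*)$.
4. Present at time $t$: in this case we integrate over the starting state with the measure $M\,dz$. Change variables from $(x,v)$ to $(x+v,v)$, and set aside $v$.

Normalize the measure on these variables to a probability $\pi$, and keep its mass as a weight at the birth. The birthplace is within $\varepsilon$ of a point $x_0$ that does not depend on these variables. The velocity $u$ of the line satisfies
$$\pi(|u-u_0|\le R)\le CR^2\qquad(u_0\in\mathbb R^3,\ R\le1). \tag{14}$$

Indeed, in case 1 the projection of $u$ on $\omega^\perp$ is Gaussian. In cases 3 and 4, $u$ has a bounded density. In case 2, $u-v_i$ is a constant multiple of $w\omega$, where $w=(v_i-v_*)\cdot\omega>0$. After integration over the component of $v_*$ orthogonal to $\omega$, the measure is at most
$$Cw\,dw\,d\omega\le C\,|u-v_i|^{-1}\,du,$$
which again gives (14).

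**Lemma 7.** Let $y(s)$ be a $V$-Lipschitz curve in $\mathbb T^3$. The $\pi$-probability that $|u|\le V$ and that the line is at some time engaged with a line following $y$ is at most $CV^4\ell^4\zeta$.

*Proof.* Lift $y$ to $\mathbb R^3$ and extend it to all times with the same Lipschitz constant. Let $s_0$ be the birth time. An engagement at age $d\in[h,T+1]$ implies
$$|x_0-du-y(s_0-d)-n|\le\zeta d+\varepsilon\le2\zeta d$$
for some $n\in\mathbb Z^3$. At most $C(VT)^3$ values of $n$ can occur.

Put $d_m=h(1+\zeta/V)^m$. If $d\in[d_m,d_{m+1}]$, then $u$ lies within $6\zeta$ of the point $(x_0-y(s_0-d_m)-n)/d_m$. At most $CV\ell/\zeta$ values of $m$ occur. Apply (14) to each of these balls. ∎

### A positive majorant

Fix the discrete data of a diagram. Drop the damping of the hidden lines, and drop the constraints that no earlier engagement occurs. The time of an engagement $(i,l)$ is still determined: it is the first time, going backward from the preceding event, at which that particular pair is engaged.

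Of the size constraints, keep only these two consequences:

- the size of the visible lines plus the number of hidden lines is at most $K$;
- each hidden line has speed at most $V$.

Now no factor that precedes the engagement of a hidden line depends on the variables set aside for it. In particular, whether a time is regular depends only on the hot lines and on birth times. By Tonelli's theorem, we may integrate these variables against $\pi$ at the engagement.

Summing over the discrete data gives a positive recursion on *reduced states*. A reduced state consists of the visible lines and the data $(s_0,x_0,\pi)$ of each hidden line. At each birth we sum over the two choices, visible or hidden. Define
$$L=D^{\#\text{hot}}\ \delta_0^{\#\text{hidden}}\prod_{i\text{ visible cold}}\delta(s)\,p(z_i).$$
Between events, $L$ does not increase as time runs backward.

**Lemma 8.** The events of one step of this recursion, weighted by the value of $L$ after the event, have total weight at most $\frac34$ times the initial value of $L$.

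*Proof. Regular events.* A newborn cold line $z$ has total weight $\delta_0+\delta(s)p(z)\le2\delta(s)p(z)$. By Lemma 3, the three integral terms in (10) replace the factor of line $i$ in $L$ by at most
$$\tfrac14(\lambda+c_0\langle v_i\rangle)\,\delta(s)p(z_i).$$

If $i$ is cold, add the term $g_i$ using (2). The total is at most $\frac12(\lambda+c_0\langle v_i\rangle)\delta(s)p(z_i)$.

If $i$ is hot, then $\delta(s)p(z_i)\le\varepsilon^{1/150}K^q=o(1)$. Also
$$g_i/M(z_i)\le A^2C_0\langle v_i\rangle\le\tfrac14c_0\langle v_i\rangle D .$$
The total is then at most $\frac12c_0\langle v_i\rangle D$.

Consider the product of $L$ and the accumulated damping factor. By (1), at regular times it decays backward at relative rate at least
$$\alpha\sum_{i\text{ hot}}c_0\langle v_i\rangle+\alpha\sum_{i\text{ visible cold}}(\lambda+c_0\langle v_i\rangle).$$
The weighted rate of regular events is at most half of this decay. So they contribute at most $L/2$.

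*Exceptional events.* Each of these multiplies $L$ by at most $C\delta_0^{-2}$. At a time that is not regular, one of three things happens.

- A line is young. Within one step this lasts at most $h'$.
- $U(Z_{\rm hot})\ge\kappa$. The integral of the damping factor over these times is at most $1/\kappa$.
- Two hot lines are within distance $r$ and have relative speed greater than $r'$. By Lemma 5 this lasts at most $CK^4Tr/r'^2=CK^4T\varepsilon^{1/16}$.

At such times the terms $\alpha\Gamma_i$ have total rate at most $C\alpha KV$. Including the last two terms of (9), exceptional events contribute at most
$$C\delta_0^{-2}\Big(\alpha KV\cdot K^4T\varepsilon^{1/16}+\alpha KT\varepsilon^2+\kappa Kh'\Big)L=o(L).$$

*Engagements.* There are at most $K^2$ choices of pair. The trajectory of the visible partner is determined by the reduced state. The conversions multiply $L$ by at most $C\delta_0^{-2}$. By Lemma 7, engagements contribute at most
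$$CK^2V^4\ell^4\zeta\,\delta_0^{-2}L\le C\ell^4\,\varepsilon^{\frac1{32}-\frac1{50}-\frac4{1000}}L=o(L).\qquad∎$$

By (13) and Lemma 8, the sum of all diagrams is at most $\sum_{n\ge0}(3/4)^nL=4L$, where $L$ is evaluated at the starting reduced state.

For an all-hot starting state, adding (12) gives
$$|F^j(t,Z)|\le5D^{|Z|}M(Z)\qquad(\|Z\|\le K_{j+1}).$$
At $t=t_{j+1}$ this proves (6) for $j+1$ and closes the induction.

Let $E_n(t,Z)$ be the value of $G$ on $n$ cold lines, where $1\le n\le\varepsilon^{-\gamma}$. On $\|Z\|\le K_{j+1}$ use the bound on diagrams and (12). On the complement use (11). This gives
$$\|E_n(t)\|_1\le4\Big(2\delta(T)\int pM\,dz\Big)^n+C^n\big(e^{-K_{j+1}}+e^{-\beta K_{j+1}/4}\big)\le(C\varepsilon^{1/150})^n .$$
Finally,
$$F^j_k=\sum_{S\subset\{1,\dots,k\}}E_{|S|}(Z_S)\prod_{i\notin S}f(z_i),\qquad E_0=1 .$$
Therefore $\|F_k^j-f^{\otimes k}\|_1\le(1+C\varepsilon^{1/150})^k-1\le Ck\varepsilon^{1/150}$. This proves Proposition A. ∎

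## 6. The evolution of observables

We use the following standard facts [1, 4, 10]; see [2, §3] for unequal spheres.

- The flow of finitely many spheres is defined almost everywhere and preserves Lebesgue measure.
- Almost every trajectory has finitely many collisions in bounded time. They are binary, non-grazing and occur at distinct times.
- *Flux formula.* Summing over the collisions of $i$ and $l$, and integrating over initial data, gives the measure
$$\varepsilon^2\sigma_{ab}^2\big((v_i-v_l)\cdot\omega\big)_+\,ds\,d\omega\,dv_l\prod_{n\ne l}dx_n\,dv_n,\qquad x_l=x_i+\varepsilon\sigma_{ab}\omega .$$
Scattering preserves this flux. The same formula, without integration over particle $i$, counts contacts with a sphere whose piecewise linear motion is prescribed.

It follows by induction on the number of particles that the constructions below are defined, and involve finitely many terms, almost everywhere.

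Configurations now carry labels and clocks. A function $\psi(I)$ may depend on the particles of $I$, on their labels, and on their future clocks. It is zero on overlapping configurations. We write
$$\int\psi\,d\Pi=\sum_{n\ge0}\frac{\mu^n}{n!}\int\mathbb E_{\rm clocks}\,\psi(z_1,\dots,z_n)\,dz_1\cdots dz_n .$$

An *interaction* is a collision or an effective ring. A *history* of $I$ is obtained by evolving $I$ alone and making a signed choice at each interaction.

- At a collision, either scatter and keep both particles $(+)$, or scatter and discard one of them $(+)$, or discard one of them without scattering $(-)$.
- At an effective ring of $(i,l)$, keep $i$ and discard $l$ $(-)$.

The particles left at the end are the *roots*. For histories on $[t_j,t_{j+1}]$, define
$$\mathsf D\psi(I)=\sum_{\text{histories of }I}(\text{product of the signs})\ \psi(\text{roots}).$$
Let $|\mathsf D|$ be the same operator without the signs. Everything below also holds for a shortened layer.

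**Lemma 9.** (a) Along the erasing dynamics of a finite configuration $Z$,
$$\sum_{I\subset Z(t_j)}\mathsf D\psi(I)=\sum_{I\subset Z(t_{j+1})}\psi(I).$$

(b) For $\psi$ invariant under relabelling,
$$\int F^j(t_j)\,\mathsf D\psi\,d\Pi=\int F^j(t_{j+1})\,\psi\,d\Pi,\qquad\int W_{1/2}\,|\mathsf D||\psi|\,d\Pi\le\int W_{3/4}\,|\psi|\,d\Pi .$$
In the first identity, $\psi$ is assumed bounded for each number of particles.

*Proof.* (a) Let $\psi_s(I)$ be the signed sum over histories on $[s,t_{j+1}]$ that start from the state of $I$ in $Z(s)$. It is constant between interactions of $Z$.

Consider an interaction of $i$ and $l$, and a set $I$ containing neither. At a collision, the rules say that the jump of $\psi_s(I\cup\{i,l\})$ is minus the sum of the jumps of $\psi_s(I\cup\{i\})$ and $\psi_s(I\cup\{l\})$. Just before an effective ring of $(i,l)$, they say that
$$\psi_s(I\cup\{i,l\})=-\psi_s(I\cup\{i\}),$$
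and both terms disappear when $i$ is erased. So $\sum_I\psi_s(I)$ is constant.

(b) Split a history at its first discard, at time $s$. Before that time the flow preserves measure, and the probability of no effective ring is $e^{-\int U}$.

By the flux formula and $\mu\varepsilon^2=\alpha$, discards at a collision give the first two terms of $\mathcal C$. Discards at a ring give the third term. The choice of the discarded label turns $1/n!$ into $1/(n-1)!$.

By induction, histories with $m$ discards correspond to the $m$-th iterate of (3). Without signs they correspond to the $m$-th iterate with $|\mathcal C|$, and Lemma 6 gives the inequality. ∎

By (a) and Möbius inversion, if $\psi$ is bounded for each number of particles, then so is $\mathsf D\psi$.

We also need a form of (b) in which some particles are held fixed. Let $\psi$ be symmetric in all labels outside a fixed set $Y$. Put
$$\mathfrak b(\psi)=\operatorname*{ess\,sup}_P\int|\psi(P\cup Z)|\,W_{3/4}(Z)\,d\Pi(Z).$$
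The supremum is over configurations $P$ and the clocks within $P$. The particles of $Z$ have new labels, outside $Y$, and all clocks involving them are averaged.

**Lemma 10.** For small $\tau$ and almost every $P$,
$$\int|\mathsf D\psi(P\cup Z)|\,W_{1/2}(Z)\,d\Pi(Z)\le2\cdot4^{|P|}e^{\beta\|P\|/8}\,\mathfrak b(\psi).$$

*Proof.* Call the particles of $P$ *pinned*. A *pinned history* of $(P,Z)$ obeys these rules.

- Pinned particles interact with each other by the erasing dynamics.
- Unpinned particles interact with each other as in a history.
- When an unpinned particle interacts with a pinned one, either it becomes pinned and the interaction takes place $(+)$, or it is discarded and nothing else happens $(-)$.

The value of a pinned history is its sign times $\sum_{P'}\psi(P'\cup Z')$. Here $Z'$ is the final unpinned set, and $P'$ runs over subsets of the final pinned set. Let $\Theta(P,Z)$ be the sum of the values.

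Repeat the proof of Lemma 9(a), summing over subsets of the unpinned particles and letting the pinned set grow by interaction. At a mixed interaction, the $(-)$ choice cancels the term in which the unpinned particle is absent. We obtain
$$\sum_{Z'\subset Z}\Theta(P,Z')=\sum_{I\subset P\cup Z}\mathsf D\psi(I).$$
Möbius inversion then gives
$$\mathsf D\psi(P\cup Z)=\sum_{P'\subset P}(-1)^{|P\setminus P'|}\,\Theta(P',Z). \tag{15}$$

Let $\Theta_m(s,P,Z)$ be the sum of the absolute values of pinned histories on $[s,t_{j+1}]$ with exactly $m$ discards or pinnings. Omit singular histories, and terminal terms for which $P'$ is in the null set excluded from $\mathfrak b(\psi)$. This changes nothing for almost every $(P,Z)$. For $\theta\in[1/2,3/4]$ put
$$w_\theta(P)=2^{|P|}e^{(3/4-\theta)\beta\|P\|/2},\qquad n_m(s,\theta)=\sup_P\frac1{w_\theta(P)}\int\Theta_m(s,P,Z)\,W_\theta(Z)\,d\Pi(Z).$$
Invariance of Lebesgue measure gives $n_0(s,3/4)\le\mathfrak b(\psi)$.

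For $m\ge1$, split at the first discard or pinning, at time $s'$. Until then $P$ and $Z$ evolve independently, and we drop the constraint that they do not meet earlier. Let $0<\eta\le3/4-\theta$.

A discard among unpinned particles replaces $W_\theta$ by $|\mathcal C|W_\theta$. By (4), this is at most $(C\alpha/\eta)W_{\theta+\eta}$.

At a mixed interaction, integrate the unpinned particle $y$ by the flux formula, or against $\mu U$ for a ring. Its weight satisfies $W_\theta(y)\,w_{\theta+\eta}(y)\le Ce^{-\beta e(y)/4}$. Since $\|P(s')\|\le\|P\|$, the resulting factor is at most
$$C\alpha\|P\|\,w_{\theta+\eta}(P)\le(C\alpha/\eta)\,w_\theta(P).$$

Consequently
$$n_m(s,\theta)\le\frac{C\alpha}\eta\int_s^{t_{j+1}}n_{m-1}(s',\theta+\eta)\,ds' .$$
Iterate with $\eta=1/(4m)$. For small $\tau$,
$$n_m(t_j,1/2)\le\frac{(C\tau m)^m}{m!}\,\mathfrak b(\psi)\le2^{-m}\,\mathfrak b(\psi).$$
Sum over $m$ and use (15). ∎

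We now fix $\tau$.

## 7. Proof of Proposition B

Fix $k\le\varepsilon^{-\gamma}$ and a time $t$ in layer $J$. In this section we shorten the last layer and set $t_{J+1}=t$. The random configuration of the erasing dynamics is denoted by $Z(s)$.

### Forbidden sets

A history on $[t_j,t_n]$, with $j<n\le J+1$, is *admissible* if it has between $1$ and $k$ roots and has size at most $K_i$ at each intermediate time $t_i$, $j<i<n$. Let $\mathcal A_j(I)$ count the admissible histories that start from $I$ at time $t_j$. Then
$$\mathcal A_j=|\mathsf D|\big(\mathbf 1_{1\le|I|\le k}+\mathcal A_{j+1}\mathbf 1_{\|I\|\le K_{j+1}}\big),\qquad\mathcal A_{J+1}=0 .$$
Put $\mathfrak a_j=\int\mathcal A_jW_{1/2}\,d\Pi$. Lemma 9(b) gives
$$\mathfrak a_j\le(C\mu)^k+e^{\beta K_{j+1}/4}\,\mathfrak a_{j+1}.$$
Since $k\ell=o(K_{J+1})$, it follows that
$$\mathfrak a_j\le e^{CK_{j+1}}. \tag{16}$$

Call $I$ *forbidden at $t_j$* if $\mathcal A_j(I)\ge1$, $\|I\|>K_j/2$, and either $\|I\|\le K_j$ or $|I|=1$. Let $B_j$ be the event that $Z(t_j)$ contains a forbidden set.

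**Lemma 11.** Outside $B_j$, every $I\subset Z(t_j)$ with $\mathcal A_j(I)\ge1$ has $\|I\|\le K_j/2$.

*Proof.* Free flight of one particle is admissible. So, outside $B_j$, every particle has size at most $K_j/2$.

Suppose that $I$ has an admissible history and $\|I\|>K_j/2$. Give each particle a *past*, initially the particle itself. At each interaction, replace the pasts of both participants by their union. Sizes of pasts are measured at time $t_j$. The pasts of the roots cover $I$.

For any set of particles present at time $s$, the union of their pasts has a history on $[t_j,s]$ with exactly these particles as roots. To construct it, follow the chosen particles backward. Whenever a followed particle interacts with a new one, follow the new one too, and declare it discarded at that interaction. Keep the original choice of whether scattering occurs. At each time, this history consists of some of the particles of the original one.

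Suppose first that some past exceeds size $K_j/2$, and consider the first time this happens. That past has size at most $K_j$. Continue the single root freely to the end of the current layer. The resulting history is admissible, so this past is forbidden.

Otherwise, add the pasts of the roots one at a time, until their union first exceeds size $K_j/2$. This union is forbidden. Both cases contradict the hypothesis. ∎

### Truncated observables

We consider two kinds of function $X$ at a time $t_n$.

- (i) $n=J+1$, and $X$ is a symmetric function of $k$ particles with $|X|\le1$.
- (ii) $1\le n\le J$, and $X$ is the indicator of the sets forbidden at $t_n$.

For a finite set of labels $Y$, let $\psi^Y_n(I)=X(I)$ if $I$ has label set $Y$, and let $\psi_n^Y(I)=0$ otherwise. For $j<n$ define
$$\bar\psi^Y_j=\mathsf D\psi^Y_{j+1},\qquad\psi_j^Y=\bar\psi_j^Y\,\mathbf 1_{\|I\|\le K_j/2}.$$
Finally put
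$$X_Y=\sum_{I\subset Z(t_n)}\psi^Y_n(I),\qquad S_Y=\sum_{I\subset Z(0)}\psi^Y_0(I).$$

Each history contributing to $\bar\psi_j^Y$ is admissible or can be continued to an admissible history. Hence
$$\sum_Y|\bar\psi_j^Y(I)|\le\mathcal A_j(I). \tag{17}$$
By Lemmas 9(a) and 11,
$$S_Y=X_Y\ \text{ for all }Y,\qquad\text{outside }B_0\cup\dots\cup B_{n-1}. \tag{18}$$

Let $\mathfrak b_j=\sup_Y\mathfrak b(\psi_j^Y)$. Then $\mathfrak b_n\le1$. Lemma 10 and the size cutoff give $\mathfrak b_j\le C^{K_j}\mathfrak b_{j+1}$. Thus
$$\mathfrak b_j\le e^{CK_j}. \tag{19}$$

**Lemma 12.** For large $\Lambda$ and $d=1,2$,
$$\Big|\,\mathbb E\sum_YS_Y^d-\int F^{n-1}(t_n)\,X^d\,d\Pi\,\Big|\le e^{-K_n}.$$

*Proof.* Take $d=2$. Let
$$\Psi_j(Z)=\sum_Y\ \sum_{I\cup I'=Z}\psi_j^Y(I)\,\psi_j^Y(I'),$$
and define $\bar\Psi_j$ in the same way from $\bar\psi_j^Y$. Then
$$\sum_{Z'\subset Z}\Psi_j(Z')=\sum_Y\Big(\sum_{I\subset Z}\psi^Y_j(I)\Big)^2 .$$
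Lemma 9(a) and Möbius inversion give $\bar\Psi_j=\mathsf D\Psi_{j+1}$. By Lemma 9(b),
$$\int F^j(t_{j+1})\,\Psi_{j+1}\,d\Pi=\int F^j(t_j)\,\bar\Psi_j\,d\Pi .$$

For $j<n$, the function $\Psi_j$ is supported on sizes at most $K_j$. There $F^j(t_j)$ equals $F^{j-1}(t_j)$, or $\rho(0)$ if $j=0$. Also $\Psi_n=X^2$ and $\int\rho(0)\Psi_0\,d\Pi=\mathbb E\sum_YS_Y^2$. So the quantity to be estimated is at most
$$\sum_{j<n}\int|F^j(t_j)|\,|\bar\Psi_j-\Psi_j|\,d\Pi .$$

In each term of $\bar\Psi_j-\Psi_j$, one of $I,I'$ has size greater than $K_j/2$. At the cost of a factor $2$, suppose that it is $I$. Write $I'=P\cup Z$, with $P\subset I$ and $Z$ disjoint from $I$. By (6),
$$|F^j(t_j,I\cup Z)|\le5\cdot8^{-|I|}\,W_0(I)\,W_{1/2}(Z).$$
Integrate over $Z$ by Lemma 10, sum over the $2^{|I|}$ choices of $P$, and sum over $Y$ by (17). The $j$-th term is at most
$$20\,\mathfrak b_{j+1}\int\mathcal A_j\,\mathbf 1_{\|I\|>K_j/2}\,W_{1/8}\,d\Pi\le20\,\mathfrak a_j\mathfrak b_{j+1}\,e^{-3\beta K_j/16}.$$
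By (16) and (19), this is at most $e^{-2K_{j+1}}$ for large $\Lambda$. Sum over $j<n$.

For $d=1$ use $\Psi_j=\sum_Y\psi_j^Y$. The same argument applies, without Lemma 10. ∎

### Conclusion

Let $X$ be of type (ii). By (6) and (16), for large $\Lambda$,
$$\int|F^{n-1}(t_n)|\,X\,d\Pi\le5e^{-\beta K_n/8}\,\mathfrak a_n\le e^{-K_{n+1}}.$$
The same calculation with $\rho(0)$ gives $\mathbb P(B_0)\le e^{-K_1}$. We now fix $\Lambda$.

On $B_n\setminus\bigcup_{j<n}B_j$, (18) gives $\sum_YS_Y^2\ge1$. This sum is nonnegative everywhere. By Markov's inequality and Lemma 12,
$$\mathbb P\Big(B_n\setminus\bigcup_{j<n}B_j\Big)\le e^{-K_{n+1}}+e^{-K_n}.$$
Hence the event $B=\bigcup_{n\le J}B_n$ has probability at most $3e^{-K_{J+1}}$.

Now let $X$ be of type (i). Only sets $Y$ of $k$ labels contribute, and there are at most $N^k$ of them. Lemma 12 and (6) give $\mathbb E\sum_YS_Y^2\le(C\mu)^k$. By (18), (7) and Cauchy–Schwarz,
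$$\Big|\,\mathbb E\sum_Y(X_Y-S_Y)\Big|\le\mathbb E\Big[\mathbf 1_B\Big(N^k+\sum_Y|S_Y|\Big)\Big]\le(C\mu)^k\,\mathbb P(B)^{1/4}.$$
Since $\mathbb E\sum_YX_Y=\frac{\mu^k}{k!}\int X\bar\rho_k(t)$, Lemma 12 with $d=1$ gives
$$\Big|\int X\,\big(\bar\rho_k(t)-F_k^J(t)\big)\Big|\le\exp\big(Ck\ell-K_{J+1}/4\big)\le\exp(-\varepsilon^{-\gamma}).$$
Both densities are symmetric, so the supremum over $X$ is their $L^1$ distance. This proves Proposition B and completes the proof of Theorem 1. ∎
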